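\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\Ke}{\mathcal K_e^n}
\newcommand{\Vb}{\overline V_q}
\newcommand{\Cb}{\overline C_q}
\newcommand{\Cpq}{\widetilde C_{p,q}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{center}
{\large\bf The critical exponent for uniqueness in the even\\ $L_p$ dual Minkowski problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 10pt

\begin{center}
\begin{minipage}{14cm}
{\bf Abstract:} For every $n\ge2$ and every real $q$ there is an exponent $p_*<q$ such that the measure $\Cpq$ determines an origin-symmetric convex body in $\R^n$ up to dilation when $p>p_*$, and does not when $p<p_*$. The same exponent is the threshold of the $L_p$ Brunn--Minkowski inequality for $\widetilde V_q$. We prove that $p_*<0$ for $q<1$, so the logarithmic inequality is not optimal there. In the plane we obtain the exact value $p_*=q-1$ for $-1\le q\le1$. In every dimension, $q-p_*=2^{-|q|/2+O(\log|q|)}$ as $|q|\to\infty$.
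\end{minipage}
\end{center}

\vskip 15pt
\section{\bf Introduction}

We work in $\R^n$, $n\ge2$, and write $\Ke$ for the class of compact convex sets $K=-K$ with interior points. Let $h_K$ and $\rho_K$ be the support function and the radial function of $K\in\Ke$, and let $\sigma$ be the uniform probability measure on $\Sp$. For $q\in\R$, Lutwak's \emph{dual quermassintegral} \cite{Lut} and its normalized form are
\[
\widetilde V_q(K)=\frac1n\int_{\Sp}\rho_K^q\,du,\qquad
\Vb(K)=\Big(\int_{\Sp}\rho_K^q\,d\sigma\Big)^{1/q}.
\]
Here and below, a power mean of order $0$ is a geometric mean.

For almost every $u\in\Sp$, the body $K$ has a unique outer unit normal $\alpha_K(u)$ at $\rho_K(u)u$. The \emph{dual curvature measure} $\widetilde C_q(K,\cdot)$ of Huang, Lutwak, Yang and Zhang \cite{HLYZ} is the image of $\frac1n\rho_K^q\,du$ under $\alpha_K$. Its $L_p$ version \cite{LYZ} is
\[
d\Cpq(K,\cdot)=h_K^{-p}\,d\widetilde C_q(K,\cdot).
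\]
The \emph{$L_p$ dual Minkowski problem} prescribes this measure, and $p=0$ gives the dual Minkowski problem. For smooth data it is the Monge--Amp\`ere equation
\begin{equation}\label{MA}
h^{1-p}|\nabla h|^{q-n}\det(h_{ij}+h\delta_{ij})=f .
\end{equation}
We call $(p,q)$ a \emph{pair of uniqueness} in $\R^n$ if any $K,L\in\Ke$ with $\Cpq(K,\cdot)=\Cpq(L,\cdot)$ are dilates. Since $\Cpq$ is homogeneous of degree $q-p$, this means $K=L$ unless $p=q$.

Uniqueness in the range $p\ge q$ needs no symmetry; see Zhao \cite{Zhao} and Xi and Zhang \cite{XZ}. On the line $p=0$, Xiong and Yang \cite{XY} proved uniqueness for $n=2$, $0<q<2$, and non-uniqueness for $q>n\ge2$. They also showed that the log Brunn--Minkowski conjecture of \cite{BLYZ}, with its equality cases, implies the corresponding statement for $\widetilde V_q$, $0<q<n$. That conjecture has since been proved in an OpenAI preprint \cite{OAI}, and Liu, Sun and Xiong \cite{LSX} characterized equality. Together these results settle $p=0$, $0<q<n$ in all dimensions.

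On the line $p=1$, Sadovsky and Zhang \cite{SZ} proved the Brunn--Minkowski inequality for $\widetilde V_q$ on $\Ke$ when $0<q\le n$. Li, Wan and Zhang \cite{LWZ} proved it for $q=n+2$ and disproved it for $q>n+2$. The range $n<q<n+2$ is due to Tao \cite{Tao} in the plane and to Hu \cite{Hu} in general. Tao also showed that for $n=2<q$ the $L_p$ inequality fails when $0<p<1$.

For $p<0<q$, Li, Liu and Lu \cite{LLL} found examples of non-uniqueness, while uniqueness is known for certain exponents when $f$ is nearly constant \cite{BCLS}. We know of no uniqueness theorem for arbitrary even data with $p<\min\{0,q\}$, or with $p<q$ and $q>n+2$. This article gives such theorems in both regions. In the plane the result is sharp.

\begin{theorem}\label{plane}
Let $-1\le q\le1$. Then $(p,q)$ is a pair of uniqueness in $\R^2$ if and only if $p\ge q-1$ and $(p,q)\ne(-2,-1)$.
\end{theorem}

\begin{theorem}\label{general}
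For every $n\ge2$ and $q\in\R$ there is $p_*=p_*(n,q)<q$ such that $(p,q)$ is a pair of uniqueness in $\R^n$ for every $p>p_*$ and for no $p<p_*$. Moreover:
\begin{enumerate}
\item[(i)] If $q<1$, then $q-1\le p_*<\min\{0,q\}$. We have $p_*=q-1$ if $n=2$ and $-1\le q\le1$, and also if $n=3$ and $q=0$.
\item[(ii)] $p_*=0$ for $1\le q\le n$, \ $p_*=1$ for $n<q\le n+2$, \ and $p_*>1$ for $q>n+2$.
\item[(iii)] For fixed $n$, \ $q-p_*=2^{-|q|/2+O(\log|q|)}$ as $|q|\to\infty$.
\end{enumerate}
\end{theorem}

Thus, for $q>0$, uniqueness extends from $p=0$ to negative $p$ exactly when $q<1$. For $q>n$, the non-uniqueness theorem of \cite{XY} extends from $p=0$ to all $p<p_*$, and $p_*$ is exponentially close to $q$.

As in \cite{XY}, these results come from an inequality for dual quermassintegrals. For a positive continuous $h$ on $\Sp$, let $[h]=\{x: x\cdot v\le h(v)\text{ for all }v\in\Sp\}$, and put
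\[
(1-t)\cdot K+_pt\cdot L=\big[((1-t)h_K^p+th_L^p)^{1/p}\big].
\]

\begin{theorem}\label{BMthm}
The inequality
\begin{equation}\label{BM}
\Vb\big((1-t)\cdot K+_pt\cdot L\big)\ge\big((1-t)\Vb(K)^p+t\,\Vb(L)^p\big)^{1/p}
\end{equation}
holds for all $K,L\in\Ke$ and $0<t<1$ if and only if $p\ge p_*(n,q)$. Equality holds only for dilates if $p>p_*$, and also if $n=2$, $-1<q\le1$ and $p=q-1$.
\end{theorem}

For $0<q<1$ this is stronger than the logarithmic inequality for $\widetilde V_q$, in every dimension. We expect that $p_*=q-1$ for $-1\le q\le1$ and all $n$, but for $n\ge3$ and $q<1$ we prove only what is stated in (i). We have no formula for $p_*$ outside $[-1,n+2]$, and we treat the endpoint $p=p_*$ only in Theorem \ref{plane}.

Part (ii) of Theorem \ref{general} rests on \cite{OAI,Hu,LWZ,Tao} and is included to complete the picture. The only other use of these works is that of \cite{OAI} in the bound $p_*<0$ for $0<q<1$, $n\ge3$. Our approach through a spectral gap follows Kolesnikov and Milman \cite{KM}; see also Hu and Ivaki \cite{HI}. The main new step is the planar estimate in Lemma \ref{gap2}.

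Section 2 expresses $p_*$ as a spectral gap. Section 3 bounds the gap from below and derives uniqueness. Section 4 constructs distinct solutions and completes the proofs of the three theorems.

\vskip 15pt
\section{\bf Preliminaries}

Let $\Cb(K,\cdot)$ be $\widetilde C_q(K,\cdot)$ normalized to total mass one. For a probability measure $\mu$, let $\|f\|_{p,\mu}$ be the $p$-mean of a positive function $f$. For a finite measure $\nu$, put $\Var_\nu z=\min_{c\in\R}\int(z-c)^2d\nu$.

We use the variational formula of \cite[Section 4]{HLYZ}: if $q\in\R$, $f$ is continuous and $\log h_t=\log h_K+tf+o(t)$ uniformly, then
\begin{equation}\label{var}
\frac{d}{dt}\log\Vb([h_t])\Big|_{t=0}=\int f\,d\Cb(K,\cdot).
\end{equation}
Let $dE$ be the invariant probability measure on great circles $E\subset\Sp$, and let $\sigma_E$ be the uniform probability measure on $E$. Then $\sigma=\int\sigma_E\,dE$, and the Blaschke--Petkantschin formula reads
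\begin{equation}\label{BP}
\iint f\,d\sigma\,d\sigma=b_n\iiint f(u,u')\sin^{n-2}\angle(u,u')\,d\sigma_E(u)\,d\sigma_E(u')\,dE
\end{equation}
with a constant $b_n>0$. The log Brunn--Minkowski inequality (\cite{BLYZ} for $n=2$, \cite{OAI} in general) states that
\begin{equation}\label{logBM}
V_n\big(\tfrac12\cdot K+_0\tfrac12\cdot L\big)^2\ge V_n(K)V_n(L),\qquad K,L\in\Ke .
\end{equation}

Call $K\in\Ke$ \emph{smooth} if it is of class $C^\infty_+$. Its norm $N=1/\rho_K$ is then smooth away from the origin, and $D^2N(u)$ is positive definite on $u^\perp$. For a smooth even function $z$ on $\Sp$, set
\[
|\nabla z|_K^2(u)=\max_{0\ne\tau\perp u}\frac{N(u)\,(\partial_\tau z)^2}{D^2N(u)(\tau,\tau)},
\qquad d\nu=N^{-q}\,d\sigma .
\]
Let $\lambda_q(K)$ be the largest constant such that
\[
\int|\nabla z|_K^2\,d\nu\ge\lambda_q(K)\Var_\nu z\quad\text{for all smooth even }z .
\]
It does not change when $K$ is dilated. We \emph{define}
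\[
\lambda(n,q)=\inf_{K\text{ smooth}}\lambda_q(K),\qquad p_*(n,q)=q-\lambda(n,q).
\]

\begin{lemma}\label{second}
Let $K$ be smooth and let $z$ be smooth and even. For small $|t|$, define $K_t\in\Ke$ by $\rho_{K_t}=\rho_Ke^{tz}$.
\begin{enumerate}
\item[(a)] Uniformly in $u$, with $v=\alpha_K(u)$,
\[
\log\frac{h_{K_t}(v)}{h_K(v)}=tz(u)+\frac{t^2}2|\nabla z|_K^2(u)+O(t^3).
\]
\item[(b)] Let $\mathcal F(Q)=\int\Omega(u,\rho_Q(u))\,d\sigma$, where $\Omega(u,\rho)$ is nondecreasing in $\rho$ and is continuous together with its $\rho$-derivatives. Suppose that
\[
\mathcal F(\tfrac12\cdot Q+_p\tfrac12\cdot Q')\ge\min\{\mathcal F(Q),\mathcal F(Q')\}\quad\text{for all }Q,Q'\in\Ke .
\]
Put $\omega=\rho\,\partial_\rho\Omega$. Then, with all functions evaluated at $(u,\rho_K(u))$,
\[
\int\big(|\nabla z|_K^2+pz^2\big)\,\omega\,d\sigma\ge\int z^2\rho\,\partial_\rho\omega\,d\sigma
\quad\text{whenever }\int z\omega\,d\sigma=0 .
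\]
\end{enumerate}
In particular, \eqref{BM} implies $p\ge p_*$.
\end{lemma}

\begin{proof}
The left side in (a) is the maximum over $x$ of $\log\big(x\cdot\nabla N(u)/N(x)\big)+tz(x)$. On the sphere, the first term has its unique maximum $0$ at $x=u$, with nondegenerate Hessian $-D^2N(u)/N(u)$. This gives (a).

Let $M_t=\frac12\cdot K_t+_p\frac12\cdot K_{-t}$. Using only the constraint with normal $v=\alpha_K(u)$, we get from (a)
\[
\rho_{M_t}\le\rho_K\exp\Big(\frac{t^2}2\big(|\nabla z|_K^2+pz^2\big)+O(t^3)\Big).
\]
On the other hand, $\mathcal F(K_{\pm t})=\mathcal F(K)+\frac{t^2}2\int z^2\rho\,\partial_\rho\omega\,d\sigma+O(t^3)$. Comparing the terms of order $t^2$ proves (b). For the last assertion take $\Omega=\rho^q/q$, or $\Omega=\log\rho$ if $q=0$.
\end{proof}

\vskip 15pt
\section{\bf The uniqueness}

We first pass from the gap to arbitrary bodies. For volume and $0\le p<1$, local-to-global principles of this kind appear in \cite{CHLL,Put}. The proof below works for all $p$ and $q$.

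\begin{lemma}\label{global}
If $p\ge p_*$, then \eqref{BM} holds. Suppose in addition that for each $C\ge1$ there is $\delta>0$ such that
\begin{equation}\label{strict}
\lambda_q(Q)\ge q-p+\delta\quad\text{for all smooth $Q$ with }\max\rho_Q\le C\min\rho_Q .
\end{equation}
Then equality in \eqref{BM} holds only for dilates, and $(p,q)$ is a pair of uniqueness. Condition \eqref{strict} holds whenever $p>p_*$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Prove the inequality.

Let $h_t=((1-t)h_K^p+th_L^p)^{1/p}$ and $\zeta=\partial_t\log h_t$, so that $\partial_t\zeta=-p\zeta^2$. For a large even integer $m$, define
\[
N_{m,t}(x)=\Big(\int(x\cdot v)^mh_t(v)^{-m}\,d\sigma(v)\Big)^{1/m}.
\]
As $m\to\infty$, these norms converge to the norm of $[h_t]$, uniformly on $\Sp\times[0,1]$. Let $Q$ be the unit ball of $N=N_{m,t}$.

Fix $u\in\Sp$ and $0\ne\tau\perp u$. Let $P$ be the probability measure proportional to $(u\cdot v)^mh_t(v)^{-m}d\sigma(v)$, and put $Y=(\tau\cdot v)/(u\cdot v)$ and $z=-\partial_t\log N$. Differentiation gives $z=\int\zeta\,dP$ and
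\[
\frac{D^2N(\tau,\tau)}N=(m-1)\Var_PY,\quad
\partial_\tau z=m\Cov_P(\zeta,Y),\quad
\partial_tz=-(m+p)\Var_P\zeta-pz^2 .
\]
So $Q$ is smooth. By the Cauchy--Schwarz inequality,
\[
\partial_tz\le-\varepsilon_m|\nabla z|_Q^2-pz^2,\qquad \varepsilon_m=\frac{(m+p)(m-1)}{m^2}\to1 .
\]
Let $\Phi_m(t)=\log\Vb(Q)$, and let $\bar\nu$ be the probability measure proportional to $N^{-q}d\sigma$. Then $\Phi_m'=\int z\,d\bar\nu$ and $\Phi_m''=\int\partial_tz\,d\bar\nu+q\Var_{\bar\nu}z$. Since $|z|\le\max|\zeta|$, we obtain, uniformly in $t$,
\begin{equation}\label{conc}
\Phi_m''+p(\Phi_m')^2\le(q-p-\varepsilon_m\lambda_q(Q))\Var_{\bar\nu}z\le-\delta\Var_{\bar\nu}z+o(1).
\end{equation}
Here $\delta=0$ in general, and $\delta>0$ under \eqref{strict}.

Put $\Psi_m=(e^{p\Phi_m}-1)/p$, or $\Psi_m=\Phi_m$ if $p=0$. By \eqref{conc}, the uniform limit $\Psi$ of $\Psi_m$ is concave. This proves \eqref{BM}.

\textbf{Step 2.} Handle equality.

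Assume \eqref{strict} and that $\Psi$ is affine, as it is if equality holds in \eqref{BM}. Then $\int_0^1\min\{t,1-t\}\Psi_m''\,dt\to0$. By \eqref{conc}, $\int_a^b\Var_{\bar\nu}z\,dt\to0$ for $0<a<b<1$. The measures $\bar\nu$ are uniformly comparable to $\sigma$, and $\log(N_{m,a}/N_{m,b})=\int_a^bz\,dt$. Hence $[h_a]$ and $[h_b]$ are dilates. Letting $a\to0$ and $b\to1$ shows that $K$ and $L$ are dilates.

\textbf{Step 3.} Prove uniqueness.

By \eqref{var}, the inequality $\Psi'(0)\ge\Psi(1)-\Psi(0)$ reads
\begin{equation}\label{Mink}
\|h_L/h_K\|_{p,\Cb(K,\cdot)}\ge\Vb(L)/\Vb(K).
\end{equation}
By Step 2, equality forces $K$ and $L$ to be dilates. Suppose $\Cpq(K,\cdot)=\Cpq(L,\cdot)$, and let $\mu$ be this measure normalized to mass one. The left side of \eqref{Mink} equals $\|h_L\|_{p,\mu}/\|h_K\|_{p,\mu}$. Exchanging $K$ and $L$ gives the reverse inequality, so equality holds.
\end{proof}

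\begin{lemma}\label{gap2}
Let $K\in\mathcal K_e^2$ be smooth. If $|q|\le1$, then $\lambda_q(K)\ge1$. If $-1<q\le1$, then $\lambda_q(K)\ge1+\delta$, where $\delta>0$ depends only on $q$ and on an upper bound for $\max\rho_K/\min\rho_K$. If $q<-1$, then $\lambda_q(K)\ge2^{q/2}/(2\pi)$.
\end{lemma}

\begin{proof}
Regard $N$ as a function of the angle $\theta\in\R/\pi\mathbb Z$. Put $R=N''+N>0$ and rescale $\nu$ so that $d\nu=N^{-q}d\theta$. Then $|\nabla z|_K^2=Nz'^2/R$.

\textbf{Step 1.} Bound the gap by an integral over level arcs.

The number $\lambda=\lambda_q(K)$ is the first positive eigenvalue of the periodic problem
\[
y'=-\lambda N^{-q}z,\qquad y=N^{1-q}z'/R .
\]
By Sturm's theorem, an eigenfunction $z$ has exactly two zeros. Between them $y$ is strictly monotone, so $z$ has exactly two critical points. For $t_0=\min z<t<t_1=\max z$, the set $I=\{z<t\}$ is therefore an arc $(\theta_-(t),\theta_+(t))$ with $\theta_+'>0>\theta_-'$. Its length $\psi$ increases from $0$ to $\pi$.

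From now on a subscript $\pm$ means evaluation at $\theta_\pm$. Put
\[
w_\pm=N_\pm^{q-1}R_\pm|\theta_\pm'|,\qquad D=\frac{\nu(I)\nu(I^c)}{\nu(I)+\nu(I^c)} .
\]
Then $y_\pm=\pm1/w_\pm$. Since $\int z\,d\nu=0$, the number $-\int_Iz\,d\nu$ is $D$ times the difference of the means of $z$ on $I^c$ and on $I$. Hence
\[
\frac1{w_+}+\frac1{w_-}=-\lambda\int_Iz\,d\nu\le\lambda D\,(t_1-t_0).
\]
Dividing by the left side and integrating in $t$ gives
\begin{equation}\label{trace}
\frac1\lambda\le\int_{t_0}^{t_1}G\,dt,\qquad G=D\,\frac{w_+w_-}{w_++w_-}.
\end{equation}

\textbf{Step 2.} Derive two estimates from convexity.

Let $x=(\cos\theta,\sin\theta)/N\in\partial K$ and $\xi=\nabla N(x)$. Define
\[
\Delta=\det(x_-,x_+)=\frac{\sin\psi}{N_+N_-},\qquad a=\xi_+\cdot x_-,\qquad b=\xi_-\cdot x_+,
\]
\[
F=\frac1\Delta\int_IN^{-2}d\theta,\qquad F^*=\frac1\Delta\int_{I^c}N^{-2}d\theta .
\]
Here $a,b\in(-1,1)$. Define also the positive functions
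\[
A=\Delta N_+R_+|\theta_+'|,\qquad B=\Delta N_-R_-|\theta_-'|,\qquad S_\pm=\frac{|\theta_\pm'|}{\Delta N_\pm^2}.
\]
Let $\perp$ denote rotation by $\pi/2$. We have $dx/d\theta=\xi^\perp/N^2$, $d\xi/d\theta=NRx^\perp$ and $\Delta\det(\xi_-,\xi_+)=1-ab$. Differentiating in $t$, we find $\Delta'=\Delta(aS_++bS_-)$ and
\begin{equation}\label{ode}
\begin{gathered}
a'=-A-(1-ab)S_-,\qquad b'=-B-(1-ab)S_+,\\
F'=(1-aF)S_++(1-bF)S_- .
\end{gathered}
\end{equation}
The first line gives our first estimate,
\begin{equation}\label{est1}
\int_{t_0}^{t_1}(A+B)\,dt\le4 .
\end{equation}

The sector of $K$ over $I$ has area $F\Delta/2$. It contains the triangle with vertices $0,x_-,x_+$. It lies strictly inside the quadrilateral bounded by the rays through $x_\pm$ and the tangent lines at $x_\pm$. Therefore
\[
1\le F<\frac{2-a-b}{1-ab}.
\]
It follows that $1-aF>0$ and $1-bF>0$, and that $J=2-a-b-(1-ab)F$ satisfies $0<J\le(1-a)(1-b)$. In $J'$ the terms containing $S_\pm$ cancel by \eqref{ode}, leaving
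\[
J'=(1-bF)A+(1-aF)B .
\]
Moreover, $(1-aF)(1-bF)=FJ+(F-1)^2$. Hence $J'\ge2\sqrt{FJAB}$, and for every $t_*\in(t_0,t_1)$,
\[
\int_{t_0}^{t_*}\sqrt{FAB}\,dt\le\sqrt{J(t_*)}\le\sqrt{(1-a)(1-b)}\,\Big|_{t_*}.
\]
Now apply this to $-z$. The arc becomes $I^c$, with endpoints $x_+$ and $-x_-$. So $(a,b)$ is replaced by $(-b,-a)$, while $A$ and $B$ are exchanged. We get
\[
\int_{t_*}^{t_1}\sqrt{F^*AB}\,dt\le\sqrt{(1+a)(1+b)}\,\Big|_{t_*}.
\]
The two right sides add up to at most $2$. The function $\vartheta=\cos^2(\psi/2)$ decreases from $1$ to $0$. Averaging over $t_*$ with respect to $-d\vartheta$ gives our second estimate,
\begin{equation}\label{est2}
\int_{t_0}^{t_1}\big(\vartheta\sqrt F+(1-\vartheta)\sqrt{F^*}\big)\sqrt{AB}\,dt\le2 .
\end{equation}

In the next two steps we use the identities
\[
w_+=AN_+^{q-2}/\Delta,\qquad w_-=BN_-^{q-2}/\Delta,
\]
and the elementary inequality
\begin{equation}\label{harm}
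\frac{XY}{X+Y}\le\gamma^2X+(1-\gamma)^2Y\qquad(X,Y>0,\ \gamma\in\R).
\end{equation}
Since $\sin\psi/\vartheta=2\tan(\psi/2)>\psi$, and similarly for $\pi-\psi$, we also have
\[
\kappa=\max\Big\{\frac{\vartheta\psi}{\sin\psi},\ \frac{(1-\vartheta)(\pi-\psi)}{\sin\psi}\Big\}<1 .
\]

\textbf{Step 3.} The case $0\le q\le1$.

By H\"older's inequality, $F\ge1$ and $\sin\psi\le\psi$,
\[
\nu(I)\le(F\Delta)^{q/2}\psi^{1-q/2}\le\sqrt F\,(N_+N_-)^{-q/2}\,\frac{\kappa\sin\psi}{\vartheta}.
\]
The same bound holds for $I^c$ with $F^*$ and $1-\vartheta$. By \eqref{harm} with $\gamma=\vartheta$,
\[
D\le\kappa\big(\vartheta\sqrt F+(1-\vartheta)\sqrt{F^*}\big)(N_+N_-)^{-q/2}\sin\psi .
\]
On the other hand,
\[
\frac{w_+w_-}{w_++w_-}\le\frac12\sqrt{w_+w_-}=\frac{\sqrt{AB}\,(N_+N_-)^{q/2}}{2\sin\psi}.
\]
By \eqref{est2}, we conclude that $\int\kappa^{-1}G\,dt\le1$.

\textbf{Step 4.} The case $q=-s<0$.

Apply \eqref{harm} with $\gamma:(1-\gamma)=N_+^{1+s/2}:N_-^{1+s/2}$. This gives
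\begin{equation}\label{wneg}
\frac{w_+w_-}{w_++w_-}\le\frac{N_+N_-}{(N_+^{1+s/2}+N_-^{1+s/2})^2}\cdot\frac{A+B}{\sin\psi}.
\end{equation}
Convexity of the norm gives
\begin{equation}\label{chord}
N(\theta)\sin\psi\le N_-\sin(\theta_+-\theta)+N_+\sin(\theta-\theta_-),\qquad\theta\in I .
\end{equation}

Let $s\le1$ and $m=(N_++N_-)/2$. The first factor on the right of \eqref{wneg} is at most $1/(4m^s)$. Integrating \eqref{chord} gives $\int_IN\,d\theta\le m\sin\psi/\vartheta$. By H\"older's inequality,
\[
\nu(I)\le\kappa^{1-s}m^s\sin\psi/\vartheta,
\]
and likewise for $I^c$ with $1-\vartheta$. So $D\le\kappa^{1-s}m^s\sin\psi$ by \eqref{harm}. With \eqref{est1}, this yields $\int\kappa^{s-1}G\,dt\le1$.

Let $s>1$ and $m=\max N_\pm$. The first factor on the right of \eqref{wneg} is at most $m^{-s}$. On the shorter of the arcs $I$ and $I^c$, \eqref{chord} gives $N\le\sqrt2\,m$. Hence $D\le\frac\pi2\,2^{s/2}m^s\sin\psi$, and $\int G\,dt\le2\pi\,2^{s/2}$.

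By \eqref{trace}, the first and last assertions of the lemma follow.

\textbf{Step 5.} Prove the strict bound for $-1<q\le1$.

Normalize $K$ so that $1/C\le N\le1$. Since $\int R\,d\theta=\int N\,d\theta$, the integral $\int w_+\,dt$ is bounded in terms of $C$ and $q$. Also $G\le Dw_+\le C'\min\{\psi,\pi-\psi\}\,w_+$. So there is $\varepsilon=\varepsilon(C,q)>0$ such that the set where $\psi\notin[\varepsilon,\pi-\varepsilon]$ contributes an amount $T\le1/2$ to $\int G\,dt$.

On the remaining set, $\kappa^{\min\{1,1+q\}}\le k$ for some $k=k(C,q)<1$. Steps 3 and 4 now give
\[
\int G\,dt\le T+k(1-T)\le\frac{1+k}2<1 .\qedhere
\]
\end{proof}

We turn to higher dimensions. Constants $c,C>0$ may change from line to line.

\begin{lemma}\label{gapn}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] If $q\le0$ or $q>n$, then $\lambda(n,q)\ge c_n(1+|q|)^{-n}2^{-|q|/2}$.
\item[(b)] If $0<q\le n$, then $\lambda(n,q)\ge q$. If $0<q<1$, then $\lambda(n,q)>q$.
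\item[(c)] $\lambda(3,0)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be smooth, let $z$ be smooth and even, and put $\mathcal E=\int|\nabla z|_K^2\,d\nu$. Normalize $K$ so that $\max_{\Sp}N=N(u_0)=1$. Then $\nabla N(u_0)=u_0$, so $|u\cdot u_0|\le N(u)\le1$ on $\Sp$.

For a great circle $E$, let $d\nu_E=N^{-q}d\sigma_E$. On $E$, the quantity $|\nabla z|_K^2$ dominates the corresponding quantity for the planar section of $K$. Hence
\begin{equation}\label{sect}
\mathcal E\ge\lambda(2,q)\int\Var_{\nu_E}z\,dE .
\end{equation}

\textbf{Step 1.} Prove (a) for $q\le0$.

Here $|\nu_E|\le1$, and $|\nu|\ge\int|u\cdot u_0|^{|q|}d\sigma\ge c_n(1+|q|)^{-n}$. By \eqref{BP},
\[
\int\Var_{\nu_E}z\,dE\ge\frac12\iiint\big(z(u)-z(u')\big)^2d\nu_E\,d\nu_E\,dE\ge\frac{|\nu|}{b_n}\Var_\nu z .
\]
Now apply \eqref{sect} and Lemma \ref{gap2}.

\textbf{Step 2.} Prove (a) for $q>n$.

For $v\in\Sp$, the function $(x\cdot v)_+^{q-n}$ is log-concave. By the Pr\'ekopa--Leindler inequality and symmetry, $\mathcal F(Q)=\int_Q|x\cdot v|^{q-n}dx$ satisfies the hypothesis of Lemma \ref{second}(b) with $p=1$. Such directional moments are also used in \cite{LWZ,Hu}. Therefore
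\begin{equation}\label{dir}
(q-1)\min_{\gamma\in\R}\int(z-\gamma)^2|u\cdot v|^{q-n}d\nu\le\int|\nabla z|_K^2\,|u\cdot v|^{q-n}d\nu\le\mathcal E .
\end{equation}

Partition $\Sp$ into at most $(5q)^n$ Borel sets $U_i$, each within distance $1/(2q)$ of a point $u_i\in\Sp$. Let $U_1$ have the largest $\nu$-measure, and let $z_1$ be the $\nu$-mean of $z$ on $U_1$.

Fix $i$. Since $z$ and $\nu$ are even, we may replace $U_i$ by $-U_i$ and so assume $u_i\cdot u_1\ge0$. Take $v=(u_1+u_i)/|u_1+u_i|$. On $U_1\cup U_i$ we have $u\cdot v\ge(1-1/q)/\sqrt2$, and thus $|u\cdot v|^{q-n}\ge2^{-q/2}/3$. By \eqref{dir}, there is $\gamma$ such that the integrals of $(z-\gamma)^2\,d\nu$ over $U_1$ and over $U_i$ are both at most $H=3\cdot2^{q/2}\mathcal E/(q-1)$. Since $\nu(U_i)\le\nu(U_1)$,
\[
\int_{U_i}(z-z_1)^2d\nu\le2H+2\nu(U_1)(\gamma-z_1)^2\le4H .
\]
Summing over $i$ gives $\Var_\nu z\le4(5q)^nH$, which proves (a).

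\textbf{Step 3.} Prove (b).

We start with the truncation argument of \cite{Sar,XY}. Let $\phi$ be smooth and decrease from $\infty$ to $0$ on $(0,\infty)$. Assume that $\log\phi(e^s)$ is concave in $s$ and that $\phi(|x|)$ is locally integrable. Then $\{\phi(|x|)\ge e^s\}$ is a ball $B_s$ whose radius is log-concave in $s$. For $M=\frac12\cdot Q+_0\frac12\cdot Q'$, it follows that
\[
M\cap B_{(s+s')/2}\supset\tfrac12\cdot(Q\cap B_s)+_0\tfrac12\cdot(Q'\cap B_{s'}).
\]
By \eqref{logBM} and the one-dimensional Pr\'ekopa--Leindler inequality, the functional
\[
\mathcal F(Q)=\int_Q\phi(|x|)\,dx=\int_\R e^sV_n(Q\cap B_s)\,ds
\]
satisfies the hypothesis of Lemma \ref{second}(b) with $p=0$. The choice $\phi(r)=r^{q-n}$ gives $\lambda(n,q)\ge q$ for $0<q<n$. For $q=n$, use \eqref{logBM} directly.

Now let $0<q<1$; constants may depend on $n$ and $q$. Put $\eta=(1-q)/2$ and take $\phi(r)=r^{q+1-n}/(r+\eta)$. Up to a constant factor, $\omega=N^{-q}/(1+\eta N)$, and
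\[
N^q\rho\,\partial_\rho\omega=q+\frac{\eta N\big(1-q(1+\eta N)\big)}{(1+\eta N)^2}\ge q+cN .
\]
Subtract a constant from $z$ so that $\int z\omega\,d\sigma=0$. Since $\omega\le N^{-q}$, Lemma \ref{second}(b) yields
\begin{equation}\label{near}
\mathcal E\ge\int z^2(q+cN)\,d\nu .
\end{equation}

This gains nothing where $N$ is small, so there we use the planar gap. Let $m_E=\max_EN=N(u_E)$. On $E$ we have $m_E|u\cdot u_E|\le N\le m_E$. Since $q+\eta<1$,
\[
\int N^{-\eta}d\nu_E\le Cm_E^{-q-\eta},\qquad|\nu_E|\ge m_E^{-q}.
\]
By the Cauchy--Schwarz inequality,
\[
\frac1{|\nu_E|}\Big(\int z\,d\nu_E\Big)^2\le Cm_E^{-\eta}\int z^2N^\eta\,d\nu_E .
\]
A random great circle through a given point $u$ is spanned by $u$ and a uniform point $v\in\Sp$, and $m_E\ge N(v)\ge|v\cdot u_0|$. So the mean of $m_E^{-\eta}$ over the circles through $u$ is at most $\int|v\cdot u_0|^{-\eta}d\sigma<\infty$. By \eqref{sect} and Lemma \ref{gap2},
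\begin{equation}\label{far}
\mathcal E\ge\int z^2(1-CN^\eta)\,d\nu .
\end{equation}

Choose $N_0>0$ with $CN_0^\eta=\eta$. For $0<\varepsilon<1$, the function
\[
(1-\varepsilon)(q+cN)+\varepsilon(1-CN^\eta)
\]
is at least $q+\varepsilon\eta$ where $N\le N_0$, and at least $q+(1-\varepsilon)cN_0-\varepsilon C$ where $N_0\le N\le1$. For small $\varepsilon$, both bounds exceed $q$. Combining \eqref{near} and \eqref{far} proves $\lambda(n,q)>q$.

\textbf{Step 4.} Prove (c).

On a great circle use the notation of Lemma \ref{gap2}, and put $g=Nz'^2/R$. The kernel $k(\theta)=\frac12|\sin\theta|$ is the fundamental solution of $d^2/d\theta^2+1$ on $\R/\pi\mathbb Z$. Hence $k*R=N$, and
\[
\int z^2-\int z\,(k*z)=-\int z'\,(k*z').
\]
By the arithmetic--geometric mean inequality,
\[
|z'(\theta)z'(\theta')|\le\frac{g(\theta)R(\theta')}{2N(\theta)}+\frac{g(\theta')R(\theta)}{2N(\theta')} .
\]
Multiply by $k(\theta-\theta')\ge0$, integrate, and use $k*R=N$. This gives $|\int z'\,(k*z')|\le\int g$. Thus
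\[
\int g\,d\sigma_E\ge\int z^2d\sigma_E-\frac\pi2\iint z(u)z(u')\sin\angle(u,u')\,d\sigma_E\,d\sigma_E .
\]
For $n=3$ we have $b_3=\pi/2$ in \eqref{BP}. Averaging over $E$ therefore gives $\mathcal E\ge\Var_\sigma z$.
\end{proof}

\vskip 15pt
\section{\bf The non-uniqueness}

The first construction is an elementary polytopal counterpart of the smooth examples in \cite{LLL}.

\begin{lemma}\label{poly}
If $p<\min\{0,q-1\}$, then $(p,q)$ is not a pair of uniqueness in $\R^n$. Consequently, $p_*\ge\min\{0,q-1\}$.
\end{lemma}

\begin{proof}
For $0<a<1$, let $P_a=\{x:\sum|x_i|\le1,\ |x_1|\le a\}$. A facet $\Gamma$ at distance $h$ from the origin contributes the mass
\[
\frac1nh^{1-p}\int_\Gamma|x|^{q-n}\,d\mathcal H^{n-1}
\]
to $\Cpq(P_a,\cdot)$. By symmetry, the two facets $x_1=\pm a$ have a common mass $m_1(a)$, and the other $2^n$ facets have a common mass $m_2(a)$. The ratio $\Theta=m_1/m_2$ is positive and continuous, and it tends to $0$ as $a\to1$.

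As $a\to0$, we have $m_2\ge ca$ and
\[
m_1\le Ca^{1-p}\int_0^1(a^2+r^2)^{(q-n)/2}r^{n-2}\,dr\le Ca^{1-p}(1+a^{q-1})\log\frac1a .
\]
So $\Theta\to0$ here as well. Hence $\Theta(a)=\Theta(a')$ for some $a\ne a'$. The bodies $P_a$ and $P_{a'}$ are not dilates, and their measures are proportional. Since $p\ne q$, dilating one of them makes the measures equal. The last assertion follows from Lemma \ref{global}.
\end{proof}

The next proof adapts the variational scheme of \cite{XY}.

\begin{lemma}\label{nonu}
If $p<p_*$, then $(p,q)$ is not a pair of uniqueness in $\R^n$.
\end{lemma}

\begin{proof}
Note that $p<p_*\le q$. Lemma \ref{poly} covers the case $q\ge1$, $p<0$. So we may assume that either $q>0$ and $p\ge0$, or $q<1$ and $p<0$.

Choose a smooth $K$ and a smooth even $z$ with
\[
\int z\,d\nu=0,\qquad\int|\nabla z|_K^2\,d\nu<(q-p)\int z^2d\nu .
\]
Let $\mu$ be $\Cpq(K,\cdot)$ normalized to mass one; it has a smooth positive density. Consider the continuous, dilation invariant functional
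\[
\mathcal J(Q)=\log\|h_Q\|_{p,\mu}-\log\Vb(Q),\qquad Q\in\Ke .
\]

\textbf{Step 1.} Show that $K$ does not minimize $\mathcal J$.

We have $\|h_Q\|_{p,\mu}/\|h_K\|_{p,\mu}=\|h_Q/h_K\|_{p,\Cb(K,\cdot)}$. So Lemma \ref{second}(a) gives
\[
\mathcal J(K_t)-\mathcal J(K)=\frac{t^2}{2|\nu|}\int\big(|\nabla z|_K^2+(p-q)z^2\big)\,d\nu+O(t^3).
\]
This is negative for small $t\ne0$.

\textbf{Step 2.} Show that a minimizer exists.

Let $r=\min\rho_Q$ and $R=\max\rho_Q$. There are unit vectors $u_0,u_1$ with
\[
\rho_Q(u)\le\min\{R,\,r/|u\cdot u_0|\},\qquad h_Q(v)\ge\max\{r,\,R|v\cdot u_1|\}.
\]
If $q>0$ and $p\ge0$, take $R=1$. Then $\log\|h_Q\|_{p,\mu}\ge\int\log|v\cdot u_1|\,d\mu\ge-C$, while $\Vb(Q)\to0$ as $r\to0$. If $q<1$ and $p<0$, take $r=1$. Then $\Vb(Q)\le C$, while $\int h_Q^p\,d\mu\to0$ as $R\to\infty$.

In both cases $\mathcal J(Q)\to\infty$ as $R/r\to\infty$. By the Blaschke selection theorem, $\mathcal J$ has a minimizer $L$. By Step 1, $L$ is not a dilate of $K$.

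\textbf{Step 3.} Show that $L$ gives a second solution.

Let $f$ be even and continuous. Since $h_{[h]}\le h$, the function
\[
t\mapsto\log\|h_Le^{tf}\|_{p,\mu}-\log\Vb([h_Le^{tf}])
\]
is minimal at $t=0$. By \eqref{var}, the even measures $\Cb(L,\cdot)$ and $h_L^p\mu$ are proportional. Since $p\ne q$, some dilate of $L$ has the same measure $\Cpq$ as $K$.
\end{proof}

\begin{remark}
In this construction $\widetilde C_q(L,\cdot)$ has a positive Lipschitz density. By \cite[Theorem 1.5]{BF}, $L$ is of class $C^2_+$ with $h_L\in C^{2,\alpha}$, and elliptic regularity then makes $L$ smooth. So in the two cases treated above, \eqref{MA} has two distinct smooth even solutions for some smooth, positive, even $f$.
\end{remark}

\begin{lemma}\label{upper}
If $q>n$, then $p_*\ge1$. If $|q|$ is sufficiently large, then $q-p_*\le C_n|q|^{n+2}2^{-|q|/2}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Prove the first assertion.

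We use Tao's parallelograms \cite{Tao}. Suppose that \eqref{BM} holds for some $0<p<1$, and put $\beta=q-n>0$. The $L_p$ combination commutes with invertible linear maps $T$. So the functional $\mathcal F(Q)=\int_Q|Tx|^\beta dx$ satisfies the hypothesis of Lemma \ref{second}(b). Letting $T$ degenerate, the same is true of $\mathcal F(Q)=\int_Q|x_1+x_2|^\beta dx$.

For $Q_{a,b}=[-a,a]\times[-b,b]\times[-1,1]^{n-2}$,
\[
\mathcal F(Q_{a,b})=c\big((a+b)^{\beta+2}-|a-b|^{\beta+2}\big).
\]
Take $a^p=1+t$ and $b^p=1-t$. The $L_p$ midpoint of $Q_{a,b}$ and $Q_{b,a}$ lies in $Q_{1,1}$. But $a+b=2+(1-p)t^2/p^2+O(t^4)$ and $|a-b|^{\beta+2}=o(t^2)$. Hence $\mathcal F(Q_{a,b})=\mathcal F(Q_{b,a})>\mathcal F(Q_{1,1})$ for small $t>0$, a contradiction. By Lemma \ref{global}, $p_*\ge1$.

\textbf{Step 2.} Prove the second assertion.

Constants depend only on $n$. Define
\[
N_1(x)=\begin{cases}
|x_1|+(1-1/q)|x_2|+2\sum_{i\ge3}|x_i|,&q>0,\\
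\max\{|x_1|,|x|/2\},&q<0,
\end{cases}
\]
and obtain $N_2$ from $N_1$ by exchanging $x_1$ and $x_2$. Let $Q_{s,t}=\{N_1\le s,\ N_2\le t\}$, with radial function $\rho_{s,t}$, and write $\rho=\rho_{1,1}$. Within distance $1/|q|$ of $e_1$ we have $\rho=1+O(1/|q|)$. Hence $\int\rho^qd\sigma\ge c|q|^{1-n}$.

Let $p=\max\{p_*,q-1\}$. Then $p<q$ by Lemma \ref{gapn}(a), and \eqref{BM} holds for this $p$. Choose $s,t$ with $s^p=1+1/|q|$ and $t^p=1-1/|q|$, so that $s,t=1+O(q^{-2})$. The bodies $Q_{s,t}$ and $Q_{t,s}$ are congruent, and their $L_p$ midpoint lies in $Q_{1,1}$. So \eqref{BM} gives
\begin{equation}\label{sign}
\operatorname{sign}(q)\int(\rho_{s,t}^q-\rho^q)\,d\sigma\le0 .
\end{equation}

Let $W=\{u\in\Sp:|\log(N_1/N_2)|\le|\log(s/t)|\}$. If $q>0$, then $|u_1|-|u_2|=O(1/q)$ on $W$, and hence $N_1,N_2\ge\sqrt2-O(1/q)$ there. If $q<0$, then $\min\{N_1,N_2\}\le1/\sqrt2$ on $\Sp$, and hence $N_1,N_2\le1/\sqrt2+O(q^{-2})$ on $W$. In both cases $\rho^q$ and $\rho_{s,t}^q$ are $O(2^{-|q|/2})$ on $W$.

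Off $W$, we have $\rho_{s,t}=s\rho$ where $N_1>N_2$, and $\rho_{s,t}=t\rho$ where $N_2>N_1$. By symmetry,
\[
\int(\rho_{s,t}^q-\rho^q)\,d\sigma=\Big(\frac{s^q+t^q}2-1\Big)\int\rho^qd\sigma+O(2^{-|q|/2}).
\]
By Taylor's formula, the expression in parentheses equals $(1+o(1))(q-p)/(2q^3)$. So \eqref{sign} gives $q-p\le C|q|^{n+2}2^{-|q|/2}$. For large $|q|$ the right side is less than $1$, which forces $p=p_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BMthm}]
Necessity of $p\ge p_*$ is in Lemma \ref{second}. Sufficiency and the equality case for $p>p_*$ are in Lemma \ref{global}. For $n=2$, $-1<q\le1$ and $p=q-1$, Lemma \ref{gap2} shows that $p\ge p_*$ and that \eqref{strict} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Lemma \ref{gapn} gives $p_*<q$. Uniqueness for $p>p_*$ is Lemma \ref{global}, and non-uniqueness for $p<p_*$ is Lemma \ref{nonu}. Part (i) follows from Lemmas \ref{gap2}, \ref{gapn} and \ref{poly}. Part (iii) follows from Lemmas \ref{gapn}(a) and \ref{upper}.

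For $1\le q\le n$, Lemmas \ref{gapn}(b) and \ref{poly} give $p_*=0$. On $\Ke$, inequality \eqref{BM} with $p=1$ holds for $n<q\le n+2$ \cite{Hu} and fails for $q>n+2$ \cite{LWZ}. Together with Theorem \ref{BMthm} and Lemma \ref{upper}, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By Theorem \ref{general}(i) and (ii), $p_*(2,q)=q-1$ for $-1\le q\le1$. So only $p=q-1$ remains. If $q>-1$, uniqueness follows from Lemmas \ref{gap2} and \ref{global}.

Let $(p,q)=(-2,-1)$. The measure $\Cpq$ of the rectangle $[-a,a]\times[-b,b]$ has mass
\[
\frac{a^3}2\int_{-b}^b(a^2+y^2)^{-3/2}dy=\frac{ab}{\sqrt{a^2+b^2}}
\]
at $\pm e_1$. By symmetry in $a$ and $b$, it has the same mass at $\pm e_2$. Hence all rectangles with $a^{-2}+b^{-2}=1$ have the same measure.
\end{proof}

\end{document}
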